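\documentclass[11pt]{amsart}
\usepackage{amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\newtheorem*{maincor}{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\B}{\operatorname{B}}
\newcommand{\C}{\operatorname{C}}

\begin{document}

\title{Corks and atlases of closed contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in dimension $2n+1\ge5$ the difference between two homotopic contact structures can be confined to a ball. There are one smooth ball $D$ in standard contact $\RR^{2n+1}$ and one contact involution near $\partial D$ such that every contact structure on a closed connected manifold is turned into every homotopic one by cutting out a copy of $D$ and regluing it by this involution. Two homotopic contact structures also become isomorphic after removing compact totally disconnected sets of Hausdorff dimension at most $n$, and this bound is sharp. Finally, we prove an $h$-principle for contact atlases. It shows that every contact structure on $S^{2n+1}$, overtwisted or not, has an atlas of two Darboux charts diffeomorphic to balls.
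\end{abstract}

\maketitle

\section{Introduction and main results}

A contact structure on a manifold $M$ of dimension $2n+1$ is a hyperplane field $\xi=\ker\alpha$ for which $\alpha\wedge(d\alpha)^n$ is a volume form. Our contact structures are co-oriented, and contact maps preserve co-orientations. The local model is the space $\RR^{2n+1}_\st$, that is, $\RR^{2n+1}$ with
\[
\xi_\st=\ker\Bigl(dz+\sum x_i\,dy_i\Bigr).
\]
An open subset of $M$ that is contactomorphic to an open subset of $\RR^{2n+1}_\st$ is a \emph{Darboux chart}. The field $\xi$ and the conformal class of $d\alpha|_\xi$ form an \emph{almost contact structure}. Two contact structures are \emph{homotopic} if they can be joined through almost contact structures, and \emph{isotopic} if an isotopy of $M$ carries one to the other. By a \emph{ball} we mean a smoothly embedded closed ball of dimension $2n+1$. Unless we say otherwise, $n\ge2$.

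Chekanov, van Koert and Schlenk \cite{CKS} compared three covering numbers of a closed contact manifold,
\[
\B(M)\le\widetilde\C(M,\xi)\le\C(M,\xi).
\]
These count, respectively, the least number of open sets diffeomorphic to $\RR^{2n+1}$, of Darboux charts diffeomorphic to $\RR^{2n+1}$, and of copies of $\RR^{2n+1}_\st$ needed to cover $M$. Their computation in dimension three rests on Eliashberg's theorem that a tight contact ball is determined by its boundary \cite{El}. They also proved that $\C\ge3$ for overtwisted spheres of any dimension, and left open whether the same holds for $\widetilde\C$ when $n\ge2$. Behind this lies a more general question.

\medskip\noindent
\textbf{Problem.} \emph{How much of the contact topology of a closed manifold can be located in a smooth ball?}

\medskip
We shall see that, beyond homotopy theory, all of it can.

\medskip\noindent
\textbf{Definition.} A \emph{contact cork} is a ball $D\subset\RR^{2n+1}_\st$ together with a smooth involution $\sigma$ of $D$ that preserves $\xi_\st$ near $\partial D$. Given a contact embedding $e\colon D\to(M,\xi)$, the \emph{twist of $\xi$ along $e$} is the contact structure equal to $e_*\sigma_*\xi_\st$ on $e(D)$ and to $\xi$ elsewhere.

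\medskip
In other words, one removes $e(D)$ and glues it back by $\sigma$.

\begin{mainthm}\label{t:cork}
For every $n\ge2$ there is a contact cork $(D,\sigma)$ with the following property. If $\xi_0$ and $\xi_1$ are homotopic contact structures on a closed connected manifold $M$ of dimension $2n+1$, then $\xi_1$ is isotopic to the twist of $\xi_0$ along a contact embedding $D\to(M,\xi_0)$.
\end{mainthm}

Borman, Eliashberg and Murphy showed that homotopic overtwisted structures are isotopic \cite{BEM}. In general, however, a homotopy class can contain infinitely many non-isomorphic contact structures \cite{Us,La1}. By Theorem~\ref{t:cork} all of them, whether overtwisted, tight or fillable, arise from any one of them through the embeddings of a single ball.

The name comes from dimension four. There, homeomorphic closed simply connected smooth manifolds differ by regluing a contractible submanifold \cite{Ak,CFHS,Ma}, and this submanifold depends on the pair. We borrow from Matveyev \cite{Ma} the device of producing an involution by exchanging two summands. In contact topology, the closest earlier results are those of Conway and Etnyre \cite{CoE} and Lazarev \cite{La2}, which relate homotopic contact structures by contact surgeries. The idea of passing through an overtwisted structure goes back to this line of work and to \cite{CMP}. What is new here is that the modification takes place in a ball, and that this ball is universal.

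One can trade the single ball for many small ones and pass to a limit.

\begin{mainthm}\label{t:cantor}
Let $\xi_0$ and $\xi_1$ be contact structures on a closed connected manifold $M$ of dimension $2n+1\ge5$ that are homotopic on the complement of a point. Then there are a homeomorphism $h$ of $M$, arbitrarily $C^0$-close to the identity, and a compact totally disconnected set $Z\subset M$ such that $h$ restricts to a smooth contactomorphism
\[
(M\setminus Z,\xi_0)\longrightarrow(M\setminus h(Z),\xi_1).
\]
Both $Z$ and $h(Z)$ have Hausdorff dimension at most $n$.
\end{mainthm}

Thus every contact sphere embeds into $\RR^{2n+1}_\st$ once a compact totally disconnected set is removed. The bound $n$ cannot be lowered, see Section~\ref{s:further}.

Our third result is an $h$-principle for atlases. A \emph{domain} is a compact submanifold of codimension zero.

\begin{mainthm}\label{t:atlas}
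Let $(M,\xi)$ be a closed connected contact manifold of dimension $2n+1\ge5$, and let $V_1,\dots,V_k$ be domains different from $M$. For each $i$ let $f_i$ be an embedding of an open neighbourhood $U_i$ of $V_i$ into a contact manifold $(N_i,\eta_i)$ of the same dimension, such that $f_i^*\eta_i$ is homotopic to $\xi|_{U_i}$. Then there are a contact structure $\xi'$ isotopic to $\xi$ and contact embeddings
\[
f_i'\colon(V_i,\xi')\to(N_i,\eta_i),\qquad i=1,\dots,k,
\]
with $f_i'$ isotopic to $f_i|_{V_i}$.
\end{mainthm}

The domains may overlap in any way and may cover $M$.

\begin{maincor}
$\widetilde\C(M,\xi)=\B(M)$ for every closed connected contact manifold of dimension at least five. In particular, $\widetilde\C(S^{2n+1},\xi)=2$ for every contact structure $\xi$ and every $n\ge2$.
\end{maincor}

This answers the question from \cite{CKS} mentioned above. Lutz \cite{Lu} asked whether an atlas of two charts characterises the standard contact sphere. The Corollary gives a negative answer for all $n\ge2$ if the charts are Darboux charts diffeomorphic to balls. We do not settle the version in which both charts must be copies of $\RR^{2n+1}_\st$.

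Section~\ref{s:tools} collects the tools, and Section~\ref{s:model} constructs the example on which all three theorems rest. Theorem~\ref{t:cork} is proved in Section~\ref{s:proof1}, Theorem~\ref{t:cantor} in Sections~\ref{s:fine} and~\ref{s:limit}, and Theorem~\ref{t:atlas} in Section~\ref{s:proof3}. Section~\ref{s:further} contains some consequences and shows that the results are sharp.

\section{Homotopies and isotopies}\label{s:tools}

Let $K\subset M$ be closed. ``Near $K$'' means on some neighbourhood of $K$, and a homotopy \emph{relative to $K$} is one that is constant near $K$. We do not need the definition of an overtwisted disc, only the following form of \cite[Theorems 1.1 and 1.2]{BEM}. Part (ii) incorporates Gray's stability theorem.

\begin{theorem}\label{t:BEM}
\emph{(i)} An almost contact structure on $M$ that is a contact structure near $K$ is homotopic relative to $K$ to a contact structure.

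\emph{(ii)} Assume that $M\setminus K$ is connected and has compact closure. If two contact structures are overtwisted on $M\setminus K$ and homotopic relative to $K$, then they are related by an isotopy that is the identity on $K$.
\end{theorem}

We call a compact subset of a contact manifold \emph{Euclidean} if it lies in a Darboux chart. The contact dilations $(x,y,z)\mapsto(tx,ty,t^2z)$ show that a neighbourhood of a Euclidean set has a contact embedding into every non-empty contact manifold of the same dimension.

\begin{lemma}\label{l:match}
Let $\xi_0$ and $\xi_1$ be homotopic relative to $K$. Let $b_j$ be balls that are Euclidean for $\xi_1$, and let $G_j\subset M\setminus K$ be disjoint connected open neighbourhoods of the $b_j$ forming a locally finite family. Then there is an isotopy $\psi_t$, compactly supported in each $G_j$ and equal to the identity elsewhere, such that $(\psi_1)_*\xi_0$ and $\xi_1$ are homotopic relative to $K\cup\bigcup b_j$.
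\end{lemma}

\begin{proof}
Choose a slightly larger ball $b_j'\subset G_j$ and a contact embedding $e_j\colon(b_j',\xi_1)\to(G_j,\xi_0)$. Since $\xi_0$ and $\xi_1$ induce the same orientation, $e_j$ preserves orientation. By the disc theorem \cite[Chapter 8]{Hi} we can choose $\psi_t$ with $\psi_1\circ e_j=\mathrm{id}$. Then $(\psi_1)_*\xi_0=\xi_1$ on $b_j'$, and the two structures are still joined by a homotopy $\theta_t$ relative to $K$.

On $b_j'$ this homotopy is a loop in the space of positive almost contact structures. That space is homotopy equivalent to $SO(2n+1)/U(n)$ and hence simply connected. Let $\theta_{t,u}$ be a based contraction of the loop, with $\theta_{t,0}=\theta_t$ and $\theta_{t,1}=\xi_1$. On $b_j'$ replace $\theta_t(x)$ by $\theta_{t,\chi(x)}(x)$, where $\chi$ is a cut-off function supported in $\Int b_j'$ and equal to $1$ near $b_j$.
\end{proof}

An arc is \emph{isotropic} if it is tangent to the contact structure. Every path can be $C^0$-approximated by an isotropic one, relative to end segments on which it is already isotropic, and by general position isotropic arcs can be made embedded; see \cite{EM,Ge}.

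\begin{lemma}\label{l:arc}
Let $P\subset(M,\xi)$ be compact, and let $c$ be an embedded isotropic arc that meets $P$ exactly in its end points. Let $g$ be an embedding of a neighbourhood of $P$ into a contact manifold $(N,\eta)$ of the same dimension, which is a contact map near the end points of $c$. Assume that $g$ sends the two ends of $c\setminus P$ into the same component of $N\setminus g(P)$. Then the germ of $g$ along $P$ extends to an embedding of a neighbourhood of $P\cup c$ that is a contact map near $c$.
\end{lemma}

\begin{proof}
Extend $g$ from the end segments to an isotropic embedding of $c$ whose interior misses $g(P)$. At a point of $c$, consider the linear isomorphisms of tangent spaces that extend the derivative of this embedding and preserve the almost contact structures. They form a connected space. We can therefore extend $g$ to a local diffeomorphism near $c$ for which $g^*\eta$ and $\xi$ agree along $c$ as almost contact structures.

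Choose contact forms for $g^*\eta$ and $\xi$ that agree at the points of $c$ and near its ends. Their convex combinations are contact forms near $c$. The Gray isotopy of this family fixes $c$ and is the identity near the ends, so it corrects $g$ to a contact map near $c$. The result is a local diffeomorphism that is injective on the compact set $P\cup c$, hence an embedding near this set.
\end{proof}

\section{An overtwisted sphere with two charts}\label{s:model}

Equip $J^1S^n=T^*S^n\times\RR$ with the contact structure $\zeta=\ker(dz-p\,dq)$, and set
\[
H=\{|p|\le1,\ |z|\le1\},\qquad \kappa_t(q,p,z)=(q,e^{-t}p,e^{-t}z).
\]
A \emph{box} in a contact manifold is a contact embedding $g$ of a neighbourhood of $H$. We use the same word for the set $g(H)$. The \emph{core} of the box is the image of the zero section. Boxes are the simplest of Giroux's contact handlebodies \cite{Gi,CM}. We need three facts about them.

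\begin{itemize}
\item[(B1)] A path of boxes is induced by an ambient contact isotopy, as one sees by cutting off its contact Hamiltonian. Applied to $g\circ\kappa_t$, this gives a contact isotopy, supported in any given neighbourhood of $g(H)$, that shrinks $g(H)$ into any given neighbourhood of the core.

\item[(B2)] A core can be moved off any locally finite family of cores by a small contact isotopy supported near it. Indeed, contact vector fields span every tangent space, and $n+n<2n+1$, so parametric transversality applies.

\item[(B3)] Let $S^{2n+1}_\st\subset\RR^{n+1}\times\RR^{n+1}$ be the unit sphere with the contact form $x\,dy-y\,dx$, and let $\Lambda_0=\{y=0\}$. Put
\[
q=\frac y{|y|},\qquad v=\frac x{|y|},\qquad z=-\langle q,v\rangle,\qquad p=-2(v+zq).
\]
Then $x\,dy-y\,dx=|y|^2(dz-p\,dq)$, and $S^{2n+1}_\st\setminus\Lambda_0$ is contactomorphic to $J^1S^n$. So every compact subset of $S^{2n+1}_\st\setminus\Lambda_0$ lies in the interior of a box in $S^{2n+1}_\st\setminus\Lambda_0$. Since the complement of a point in $S^{2n+1}_\st$ is $\RR^{2n+1}_\st$, every box is Euclidean.
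\end{itemize}

The next lemma is a special case of Giroux's splitting of an open book into two contact handlebodies. We give a direct argument.

\begin{lemma}\label{l:boxes}
There is an overtwisted contact manifold $X$, diffeomorphic to $S^{2n+1}$, that is covered by the interiors of two boxes.
\end{lemma}

\begin{proof}
Let $W=\{|p|\le1\}\subset T^*S^n$ and $\lambda=-p\,dq$. Let $\tau$ be the Dehn--Seidel twist, and write $(\tau^{\pm1})^*\lambda=\lambda-df_\pm$. After conjugating by a fibrewise scaling, we may assume that $\tau$ and $f_\pm$ are supported in $\{|p|<0.01\}$ and that $|f_\pm|<0.01$. Let $Y_\pm$ be the contact open book with page $W$ and monodromy $\tau^{\pm1}$. It is the quotient of $(W\times\RR,dz+\lambda)$ by
\[
(w,z)\mapsto\bigl(\tau^{\pm1}(w),\,z+f_\pm(w)-1\bigr),
\]
completed by a binding neighbourhood $\partial W\times D^2$ that does not depend on the sign. For the appropriate choice of the sign of $\tau$, the following two facts hold.
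\begin{itemize}
\item $Y_+$ is $S^{2n+1}_\st$, and the zero section of the page $\{z=0\}$ corresponds to $\Lambda_0$. This is the positive stabilisation of the trivial open book, given by the function $\sum(x_j+iy_j)^2$; see \cite{Gi,vK,CMP}.
\item $Y_-$ is the negative stabilisation of the trivial open book. It is overtwisted, because every contact manifold with a negatively stabilised compatible open book is overtwisted \cite[Theorem 1.1]{CMP}.
\end{itemize}
Reversing $z$ inverts the monodromy, so $X:=Y_-$ is diffeomorphic to $Y_+$.

For $r\le0.4$ the set $\{|p|\le r,\ |z|\le r\}$ projects to a box $Q_\pm(r)\subset Y_\pm$. The binding neighbourhood, the region $\{|p|>0.01\}$ and the region $\{0.05<z<0.95\}$ together form an open set $G$ common to $Y_+$ and $Y_-$. We have
\[
Y_+\setminus Q_+(0.1)\subset G,\qquad Y_-\setminus Q_-(0.3)\subset G\setminus Q_+(0.2).
\]
By (B3) there is a box in $Y_+\setminus\Lambda_0$ whose interior contains $Y_+\setminus\Int Q_+(0.2)$. By (B1), a contactomorphism $\varphi$ supported in $\Int Q_+(0.2)$ moves $Q_+(0.1)$ off this box. The image of the box under $\varphi^{-1}$ then lies in $G$ and is thus a box in $Y_-$. Its interior and the interior of $Q_-(0.4)$ cover $Y_-$.
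\end{proof}

\begin{lemma}\label{l:balls}
There is a ball $A\subset X$ such that each of the balls $A$ and $X\setminus\Int A$ lies in the interior of a box.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the core of one of the two boxes from Lemma~\ref{l:boxes}. Shrinking this box by (B1) enlarges the other one. Hence
\begin{equation}\label{e:compl}
\text{every compact subset of $X\setminus\Lambda$ lies in the interior of a box.}
\end{equation}
The same then holds for every Legendrian sphere $\Lambda'$ that is Legendrian isotopic to $\Lambda$. It suffices to find such a $\Lambda'$ and a ball $A$ with $\Lambda'\subset\Int A$ and $A\subset X\setminus\Lambda$. The complement of $\Int A$ is a ball by the disc theorem, and it misses $\Lambda'$.

Let $f$ be a $C^1$-small Morse function on $S^n$ with regular value $0$. Its $1$-jet $\Lambda_f$ is a Legendrian sphere in the box around $\Lambda$. It is disjoint from $\Lambda$ and Legendrian isotopic to it. As $t$ grows from $0$ to $T=2\max|f|$, the sphere $\Lambda_{f+t}$ crosses $\Lambda$ once for each critical point of $f$ with negative critical value. The crossing is transverse. Up to a global sign, its sign is that of the determinant of the Hessian. Moreover, $\Lambda_{f+T}$ is isotopic in $X\setminus\Lambda$ to a constant push-off of $\Lambda$. Therefore
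\[
\operatorname{lk}(\Lambda_f,\Lambda)=\ell\pm\chi(\{f\le0\}),
\]
where the integer $\ell$ and the sign do not depend on $f$. Since $n\ge2$, every integer is the Euler characteristic of a regular neighbourhood of a graph in $S^n$. So we can choose $f$ such that $\Lambda':=\Lambda_f$ has linking number zero with $\Lambda$.

By general position $X\setminus\Lambda$ is $(n-1)$-connected. By the Hurewicz theorem and Alexander duality, the linking number identifies $\pi_n(X\setminus\Lambda)$ with $\ZZ$. Thus $\Lambda'$ is null-homotopic in $X\setminus\Lambda$. For $n\ge2$, homotopic embeddings of $S^n$ into a simply connected $(2n+1)$-manifold are isotopic \cite{Ha}. So $\Lambda'$ is smoothly isotopic in $X\setminus\Lambda$ to a sphere inside a small ball, and isotopy extension provides $A$.
\end{proof}

The ball $X\setminus\Int A$ is Euclidean, so a neighbourhood of it has a contact embedding into $S^{2n+1}_\st$. By the disc theorem, the germ of this embedding extends to a diffeomorphism $X\to S^{2n+1}$. Pulling back the standard structure, we obtain a second contact structure $\zeta'$ on $X$. It is contactomorphic to $S^{2n+1}_\st$ and agrees with the overtwisted structure outside a compact subset of $\Int A$.

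Fix a box containing $A$ in its interior and identify it with $H$. From now on,
\[
A\subset\Int H,
\]
and $H$ carries two contact structures $\zeta$ and $\zeta'$ that agree near $H\setminus\Int A$. For a box $g$ in a contact manifold $(M,\eta)$, let $\eta[g]$ be the contact structure obtained from $\eta$ by replacing $g_*\zeta$ with $g_*\zeta'$ on $g(A)$. We use the same notation for a locally finite family of disjoint boxes.

\begin{proposition}\label{p:model}
\emph{(i)} For every diffeomorphism $\psi$ we have $\psi_*(\eta[g])=(\psi_*\eta)[\psi\circ g]$. If $g$ and $g'$ are joined by a path of boxes, then $\eta[g]$ and $\eta[g']$ are isotopic.

\emph{(ii)} The ball $g(A)$ is Euclidean both for $\eta$ and for $\eta[g]$.

\emph{(iii)} Let $\beta$ be a ball in a contact manifold $(M,\xi)$. Then there are a contact structure $\xi^\#$, which is overtwisted on $\Int\beta$, and a box $g$ in $(\Int\beta,\xi^\#)$, such that $\xi^\#[g]=\xi$.
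\end{proposition}

\begin{proof}
The formula in (i) is clear, and the second claim follows from it and (B1).

Choose a point $x\in X\setminus H$. Then $(X\setminus\{x\},\zeta')$ is contactomorphic to $\RR^{2n+1}_\st$. Together with (B3) this proves (ii).

Contactomorphisms act transitively on $X$, so $X$ has an overtwisted disc that misses $x$. Let $P\subset X\setminus\{x\}$ be the union of this disc and $H$. It is Euclidean for $\zeta'$. Embed a neighbourhood of $P$, with the structure $\zeta'$, into $(\Int\beta,\xi)$. On its image, replace $\zeta'$ by the overtwisted structure of $X$. This yields $\xi^\#$ and $g$.
\end{proof}

\section{Proof of Theorem~\ref{t:cork}}\label{s:proof1}

\noindent\textbf{Idea of the proof.}
We write $\xi_0$ and $\xi_1$, up to isotopy, as $\eta[g_0]$ and $\eta[g_1]$ for one overtwisted structure $\eta$. Since boxes can be shrunk onto Legendrian spheres, we can make $g_0$ and $g_1$ disjoint. Then $\xi_0$ contains $(A,\zeta')$ in the first box and $(A,\zeta)$ in the second, and for $\xi_1$ it is the other way round. The cork consists of these two balls and a tube joining them, and the involution exchanges the balls.

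\medskip\noindent\textbf{1. Construction of the cork}

\smallskip
Take two copies $W_0,W_1$ of the Liouville domain $(W,\lambda)$. The Weinstein $1$-handle in $\RR^{2n}$ has the Liouville field
\[
-x_1\partial_{x_1}+2y_1\partial_{y_1}+\tfrac12\sum_{j\ge2}\bigl(x_j\partial_{x_j}+y_j\partial_{y_j}\bigr),
\]
see \cite{CE}. The map $(x_1,y_1)\mapsto(-x_1,-y_1)$ preserves the handle and its Liouville form, and it exchanges the two feet. Attach one foot to $W_0$, and attach the other foot to $W_1$ by the same attaching map composed with this involution. We obtain a Liouville domain $(\widehat W,\widehat\lambda)$ with an involution that preserves $\widehat\lambda$ and exchanges $W_0$ with $W_1$.

Set $\widehat H=\widehat W\times[-1,1]$ and $\widehat\zeta=\ker(dz+\widehat\lambda)$. This manifold contains two copies $H_i=W_i\times[-1,1]$ of $H$, which are exchanged by a contact involution $\sigma$. They are joined by the isotropic arc $c$ given by the core of the handle at height $z=0$. If $\phi^t$ is the Liouville flow, then
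\[
\widehat\kappa_t(w,z)=(\phi^{-t}(w),e^{-t}z),\qquad t\ge0,
\]
are contact embeddings of $\widehat H$ into itself. They restrict to $\kappa_t$ on each $H_i$, and for large $t$ they map $\widehat H$ into any given neighbourhood of $H_0\cup c\cup H_1$.

Let $A_i\subset H_i$ be the two copies of $A$. Join $A_0$ to an end point of $c$ by an arc in $H_0$. This arc, its image under $\sigma$ and $c$ form an invariant arc from $A_0$ to $A_1$, which we smooth. Let $D\subset\Int\widehat H$ be an invariant smooth regular neighbourhood of the union of this arc with $A_0\cup A_1$. Then $D$ is a ball.

Let $\eta_i$ be the contact structure on $D$ obtained from $\widehat\zeta$ by replacing $\zeta$ with $\zeta'$ on $A_i$. Then $\sigma_*\eta_0=\eta_1$, and $\eta_0=\eta_1$ near $\partial D$. Our cork is $(D,\eta_0)$ with the involution $\sigma$. We shall see below that it embeds into $\RR^{2n+1}_\st$.

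\begin{lemma}\label{l:join}
Let $g_0,g_1$ be boxes in a connected contact manifold $(M,\eta)$. Then there is a contact embedding $E\colon\widehat H\to M$ such that $E|_{H_i}$ is joined to $g_i$ by a path of boxes for $i=0,1$.
\end{lemma}

\begin{proof}
By (B2) we may assume that the cores are disjoint. For large $t$, the maps $g_i\circ\widehat\kappa_t$ are then defined near $H_i$ and have disjoint images. The images of $H_0$ and $H_1$ are thin tubular neighbourhoods of the cores, so their complement is connected. Lemma~\ref{l:arc} extends these two maps to a contact embedding $g$ of a neighbourhood of $H_0\cup c\cup H_1$. Put $E=g\circ\widehat\kappa_{t'}$ with $t'$ large. Then $E|_{H_i}=g_i\circ\kappa_{t+t'}$.
\end{proof}

\noindent\textbf{2. End of the proof}

\smallskip
Let $\xi_0$ and $\xi_1$ be homotopic. By Lemma~\ref{l:match} we may assume, after an isotopy of $\xi_0$, that they are homotopic relative to a ball $\beta$. Apply Proposition~\ref{p:model}(iii) in $\beta$ to both structures in the same way. We obtain homotopic overtwisted structures $\xi_0^\#$, $\xi_1^\#$ and a box $g$ with $\xi_i^\#[g]=\xi_i$.

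By Theorem~\ref{t:BEM}(ii) there is a diffeomorphism $\psi$, isotopic to the identity, with $\psi_*\xi_0^\#=\xi_1^\#=:\eta$. For the boxes $g_0=\psi\circ g$ and $g_1=g$ in $(M,\eta)$ we have
\[
\eta[g_0]=\psi_*\xi_0,\qquad\eta[g_1]=\xi_1 .
\]
Let $E$ be given by Lemma~\ref{l:join}. By Proposition~\ref{p:model}(i), the structure $\xi_i':=\eta[E|_{H_i}]$ is isotopic to $\xi_i$. It equals $E_*\eta_i$ on $E(D)$ and $\eta$ elsewhere. So $E|_D$ is a contact embedding of $(D,\eta_0)$ into $(M,\xi_0')$, and the twist of $\xi_0'$ along it is $\xi_1'$. The isotopy from $\xi_0'$ to $\xi_0$ carries $E|_D$ to the required embedding.

Finally, take both $(M,\xi_0)$ and $(M,\xi_1)$ to be $S^{2n+1}_\st$. We see that $(D,\eta_0)$ embeds into $S^{2n+1}_\st$, and hence into $\RR^{2n+1}_\st$. \qed

\section{Proof of Theorem~\ref{t:cantor}. Part I}\label{s:fine}

We now prove a local version of Theorem~\ref{t:cork}, which is also the main step towards Theorem~\ref{t:atlas}. For $r>0$, the \emph{$r$-content} of a subset of a Riemannian manifold is the infimum of $\sum(\diam U_j)^r$ over all countable covers $\{U_j\}$ of the subset.

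\begin{proposition}\label{p:fine}
Let $M$ be a manifold of dimension $2n+1\ge5$, not necessarily compact, with a distance function, and let $\eps\colon M\to\,]0,\infty[$ be continuous. Let $\xi_0$ and $\xi_1$ be contact structures that are homotopic relative to a closed set $K$. Then there are an isotopy $\Psi_t$, equal to the identity near $K$, and a locally finite family of disjoint balls in $M\setminus K$, with union $Y$, such that for $\Psi=\Psi_1$:
\begin{itemize}
\item[(a)] $\Psi_*\xi_0=\xi_1$ near $M\setminus\Int Y$;
\item[(b)] each of the balls is Euclidean for $\xi_1$;
\item[(c)] $\dist(x,\Psi_t(x))<\eps(x)$ for all $x$ and $t$, and a ball containing $x$ has diameter $<\eps(x)$.
\end{itemize}
Given also Riemannian metrics $m_0,m_1$ and numbers $r>n$ and $\delta>0$, one can arrange that
\begin{itemize}
\item[(d)] $\Psi^{-1}(Y)$ has $r$-content $<\delta$ for $m_0$, and $Y$ has $r$-content $<\delta$ for $m_1$.
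\end{itemize}
\end{proposition}

\begin{proof}
Choose a smooth triangulation $T$ of $M$, and let $T_K$ be the union of the closed simplices that meet $K$. This is a closed neighbourhood of $K$. We take $T$ so fine that the homotopy is constant near $T_K$. A further condition on $T$ will be imposed at the end.

For a simplex $s$ not contained in $T_K$, let $O_s$ be the open star of its barycentre in the barycentric subdivision. The set $O_s$ is connected, has compact closure and contains the interior of $s$. It misses $T_K$ and all simplices of smaller dimension. For distinct simplices of equal dimension these sets are disjoint. Below, $s$ always denotes a simplex not contained in $T_K$.

\medskip\noindent\textbf{1. Overtwisting both structures.}
Choose disjoint connected open sets $G_s\subset O_s$, so small that their union has $r$-content $<\delta/2$ for both metrics. Choose balls $\beta_s\subset G_s$ that are Euclidean for $\xi_1$. Lemma~\ref{l:match} gives an isotopy supported in $\bigcup G_s$, ending at a map $\psi'$, such that $\psi'_*\xi_0$ and $\xi_1$ are homotopic relative to
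\[
P_{-1}:=T_K\cup\bigcup\beta_s .
\]
Apply Proposition~\ref{p:model}(iii) to both structures in every $\beta_s$. We obtain contact structures $\xi_0^\#$ and $\eta$, homotopic relative to $P_{-1}$ and overtwisted in every $\beta_s$, and boxes $g_s$ in $\Int\beta_s$, such that
\[
\xi_0^\#[\{g_s\}]=\psi'_*\xi_0,\qquad\eta[\{g_s\}]=\xi_1 .
\]

\medskip\noindent\textbf{2. A small isotopy from $\xi_0^\#$ to $\eta$.}
Let $P_k$ be the union of $P_{-1}$ and the $k$-skeleton of $T$. Starting from $\eta_{-1}=\xi_0^\#$, we construct contact structures $\eta_k$ that are homotopic to $\eta$ relative to $P_k$. Moreover, $\eta_k$ will be obtained from $\eta_{k-1}$ by an isotopy that is the identity outside
\[
O^k:=\bigcup_{\dim s=k}O_s .
\]

Let $\theta_t$ be a homotopy from $\eta_{k-1}$ to $\eta$ relative to $P_{k-1}$. Its support meets each $k$-simplex $s$ in a compact subset of the interior of $s$. Choose $\chi\colon M\to[0,1]$ equal to $1$ near these compact sets, compactly supported in each $O_s$ with $\dim s=k$, and zero elsewhere. Consider the almost contact structure
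\[
\theta'(x)=\theta_{\chi(x)}(x).
\]
It is joined to $\eta_{k-1}$ by the homotopy $\theta_{t\chi}$, relative to $M\setminus O^k$. It is joined to $\eta$ by the homotopy $\theta_{\chi+t(1-\chi)}$, relative to $P_k$. In particular, $\theta'$ is a contact structure near $P_k\cup(M\setminus O^k)$. By Theorem~\ref{t:BEM}(i) it is homotopic, relative to this closed set, to a contact structure $\eta_k$.

Then $\eta_k$ is homotopic to $\eta$ relative to $P_k$, and to $\eta_{k-1}$ relative to $M\setminus O^k$. Both $\eta_{k-1}$ and $\eta_k$ equal $\eta$ on $\beta_s$, so both are overtwisted on $O_s$. Applying Theorem~\ref{t:BEM}(ii) in each component $O_s$ of $O^k$, we obtain the required isotopy.

Since $P_{2n+1}=M$, we have $\eta_{2n+1}=\eta$. Composing the $2n+2$ isotopies gives a diffeomorphism $\psi$ with $\psi_*\xi_0^\#=\eta$.

\medskip\noindent\textbf{3. Separating the boxes.}
In $(M,\eta)$ we now have two locally finite families of disjoint boxes, $\{g_s\}$ and $\{\psi\circ g_s\}$. By (B2), a contact isotopy supported in $\bigcup\psi(\beta_s)$ moves the cores of the second family off those of the first. The two unions of cores are then disjoint closed sets, so they have disjoint neighbourhoods. Shrink the boxes into these neighbourhoods by (B1).

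Altogether we find contact isotopies of $\eta$, supported in $\bigcup\beta_s$ and in $\bigcup\psi(\beta_s)$ and ending at maps $\varphi$ and $\varphi'$, such that the boxes $\varphi\circ g_s$ are disjoint from the boxes $\varphi'\circ\psi\circ g_s$. Put
\[
\Phi=\varphi^{-1}\varphi'\psi\psi',\qquad g_s'=\varphi^{-1}\varphi'\psi\circ g_s .
\]
All the boxes $g_s$ and $g_s'$ are disjoint, and
\[
\Phi_*\xi_0=\eta[\{g_s'\}],\qquad\xi_1=\eta[\{g_s\}] .
\]
So $\Phi$ and the balls $g_s(A)$, $g_s'(A)$ satisfy (a). They satisfy (b) by Proposition~\ref{p:model}(ii).

\medskip\noindent\textbf{4. The estimates.}
The balls $g_s(A)$ and $\Phi^{-1}(g_s'(A))$ lie in $G_s$. The maps $g_s'$ are boxes for $\xi_1$, and the maps $\Phi^{-1}\circ g_s$ are boxes for $\xi_0$. A countable union of cores has $r$-content zero, so it has neighbourhoods of $r$-content $<\delta/2$.

Shrink the boxes $g_s'$ into such a neighbourhood, for the metric $m_1$, by a contact isotopy of $\xi_1$. Shrink the boxes $\Phi^{-1}\circ g_s$ into such a neighbourhood, for the metric $m_0$, by a contact isotopy of $\xi_0$. Call the resulting maps $\rho_1$ and $\rho_0$. We choose their supports so close to these boxes that $\rho_1$ fixes all $g_s(H)$ and $\rho_0$ fixes all $\Phi^{-1}(g_s'(H))$. Then $\Psi=\rho_1\Phi\rho_0^{-1}$ and the images under $\rho_1$ of our balls satisfy (a), (b) and (d).

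It remains to arrange (c). The isotopy $\Psi_t$ is a concatenation of isotopies whose number depends only on $n$. Each of them is supported in a disjoint union of sets, and each of these sets lies in some $O_s$ or in the image of some $O_s$ under previously constructed maps or their inverses. The same is true of each ball. Hence there is a number $\nu$, depending only on $n$, with the following property: any two points of one ball, or of one track $\{\Psi_t(x)\}$, are joined by a chain of at most $\nu$ consecutively intersecting simplices. So (c) holds if $T$ was chosen so fine that $\dist(x,y)<\eps(x)/2$ whenever $x$ and $y$ are joined by such a chain. All the isotopies fix $T_K$, and the balls miss it.
\end{proof}

\section{Proof of Theorem~\ref{t:cantor}. Part II}\label{s:limit}

Fix a Riemannian metric $m$ on $M$. For $k\ge1$ we construct a homeomorphism $h_k$ of $M$, a closed countable set $F_k$, and a family of disjoint balls in $M\setminus F_k$ that is locally finite in $M\setminus F_k$. Writing $Y_k$ for the union of these balls, we require:
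\begin{itemize}
\item[(i)] $h_k$ restricts to a diffeomorphism $M\setminus h_k^{-1}(F_k)\to M\setminus F_k$;
\item[(ii)] $(h_k)_*\xi_0=\xi_1$ near the closed subset $K_k:=M\setminus(F_k\cup\Int Y_k)$ of $M\setminus F_k$;
\item[(iii)] the balls have diameter $<1/k$, and both $Y_k$ and $h_k^{-1}(Y_k)$ have $(n+\frac1k)$-content $<1/k$.
\end{itemize}

Put $h_0=\mathrm{id}$ and $K_0=\emptyset$, and let $F_1$ consist of a point on whose complement $\xi_0$ and $\xi_1$ are homotopic. For $k\ge1$, obtain $F_{k+1}$ from $F_k$ by adding one interior point of each ball of $Y_k$. This set is again closed. A punctured ball deformation retracts onto a collar of its boundary. Therefore, for every $k\ge0$, the structures $(h_k)_*\xi_0$ and $\xi_1$ on $M\setminus F_{k+1}$ are homotopic relative to $K_k$.

Apply Proposition~\ref{p:fine} to these two structures, with the distance of $M$ and with
\[
\eps(x)=\min\{\eps_k,\tfrac12\dist(x,F_{k+1})\},\quad m_0=(h_k)_*m,\quad m_1=m,\quad r=n+\tfrac1{k+1},\quad\delta=\tfrac1{k+1}.
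\]
Here $\eps_k<\frac1{k+1}$ is a positive number that is specified below. Extend the resulting diffeomorphism $\Psi$ by the identity on $F_{k+1}$. By (c) the extension is a continuous bijection of $M$, hence a homeomorphism. Put $h_{k+1}=\Psi\circ h_k$, and let $Y_{k+1}$ be the union of the new balls. Then (i)--(iii) hold for $k+1$.

The map $h_k^{-1}$ is uniformly continuous. Given $\eps'>0$, we can thus choose $\eps_k$ so small that
\[
\dist(h_{k+1},h_k)<2^{-k-1}\eps',\qquad\dist(h_{k+1}^{-1},h_k^{-1})<2^{-k-1}\eps' .
\]
Then $h_k$ and $h_k^{-1}$ converge uniformly, and $h=\lim h_k$ is a homeomorphism $\eps'$-close to the identity.

The sets $Z_k=F_k\cup Y_k$ are compact and decreasing. All corrections after step $k$ are the identity outside $Z_k$. So $h^{-1}=h_k^{-1}$ on $M\setminus Z_k$, and $h^{-1}(Z_k)=h_k^{-1}(Z_k)$. Set
\[
Z'=\bigcap_k Z_k,\qquad Z=h^{-1}(Z').
\]
By (i) and (ii), $h$ is a contactomorphism $(M\setminus Z,\xi_0)\to(M\setminus Z',\xi_1)$. The sets $F_k$ are countable, so (iii) shows that $Z$ and $Z'$ have zero $r$-content for every $r>n$. Their Hausdorff dimension is therefore at most $n$.

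Finally, $Z_k$ is a disjoint union of countably many balls and points. By Sierpi\'nski's theorem \cite[Theorem 6.1.27]{En}, a compact connected subset of $Z_k$ lies in one of them. So every component of $Z'$ has diameter $<1/k$ for all $k$, and is a point. \qed

\section{Proof of Theorem~\ref{t:atlas}}\label{s:proof3}

\noindent\textbf{Idea of the proof.}
By Proposition~\ref{p:fine}, each $f_i$ can be made a contact map away from finitely many small balls, which we call holes. We then move the domains so that the holes of $f_i$ lie outside $V_i$. On the way, a hole may enter other domains. This does no harm, because holes are Euclidean.

\medskip
After adding collars we may assume that the hypersurfaces $\partial V_i$ are pairwise transverse. Choose $\mu>0$ such that the closed $4\mu$-neighbourhood of $V_i$ lies in $U_i$ for each $i$. Let $V_i^+$ be the closed $2\mu$-neighbourhood of $V_i$.

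\medskip\noindent\textbf{1. The holes}

\smallskip
We claim that there are finitely many disjoint balls, the \emph{holes}, and embeddings $g_i\colon U_i\to N_i$ isotopic to $f_i$, with the following properties. Each hole has diameter $<\mu$, is Euclidean for $\xi$, and has a colour in $\{1,\dots,k\}$. The map $g_i$ is a contact map for $\xi$ near the set obtained from $V_i^+$ by removing the interiors of the holes of colour $i$.

Assume that this has been achieved for the colours less than $i$. Let $K$ be the union of the existing holes that meet the closed $3\mu$-neighbourhood of $V_i$. Then $K\subset U_i$. By Lemma~\ref{l:match}, after precomposing $f_i$ with an isotopy of $U_i$, the structures $f_i^*\eta_i$ and $\xi$ are homotopic relative to $K$.

Apply Proposition~\ref{p:fine} on $U_i$ with $\xi_0=f_i^*\eta_i$, $\xi_1=\xi$ and $\eps=\mu$, and set $g_i=f_i\circ\Psi^{-1}$. The holes of colour $i$ are those balls of the proposition that meet $V_i^+$. There are finitely many of them. They miss $K$, and by the choice of $K$ they miss all earlier holes. The claim follows by induction.

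\medskip\noindent\textbf{2. Admissible positions}

\smallskip
An \emph{admissible position} consists of a diffeomorphism $\Theta$ of $M$ isotopic to the identity and of embeddings $g_i$ of neighbourhoods of $\Theta(V_i)$ into $N_i$, such that for all $i$:
\begin{itemize}
\item $\Theta(\partial V_i)$ misses all holes;
\item $g_i\circ\Theta|_{V_i}$ is isotopic to $f_i|_{V_i}$;
\item $g_i$ is a contact map for $\xi$ near the set obtained from $\Theta(V_i)$ by removing the interiors of the holes of colour $i$.
\end{itemize}
The holes themselves never move.

An admissible position exists. Enclose the holes in disjoint, slightly larger balls of diameter $<\mu$. Choose an isotopy $\Theta_t$ supported in these balls such that, for every hole $b$, the set $\Theta_1^{-1}(b)$ is a tiny ball missing all $\partial V_i$. Since $\Theta_t(V_i)\subset V_i^+$ for all $t$, the map $\Theta_1$ and the embeddings $g_i$ from Step~1 form an admissible position.

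It suffices to find an admissible position in which, for every $i$, no hole of colour $i$ lies in $\Theta(V_i)$. The theorem then holds with $\xi'=\Theta^*\xi$ and $f_i'=g_i\circ\Theta$.

\medskip\noindent\textbf{3. End of the proof}

\smallskip
Call the components of $M\setminus\bigcup\partial V_i$ \emph{chambers}. Two chambers are \emph{adjacent} if they lie on the two sides of a point that belongs to exactly one of the $\partial V_i$. Since $M$ is connected and the boundaries are transverse, any two chambers are joined by a chain of adjacent ones. An admissible position assigns to each hole $b$ the chamber containing $\Theta^{-1}(b)$.

\begin{lemma}\label{l:move}
One can change an admissible position so that the chamber of a given hole is replaced by a given adjacent chamber, while the chambers of the other holes stay the same.
\end{lemma}

\begin{proof}
To simplify notation, assume that $\Theta=\mathrm{id}$. Let the hole $b$ lie in the chamber $R$, and let $R'$ be adjacent to $R$ across a point $y\in\partial V_l$. After moving $y$ slightly we may assume that $\xi$ is transverse to $\partial V_l$ at $y$. The complement of the holes in $R$ is connected. So there is an embedded isotropic arc $c$ from $y$ to $\partial b$, transverse to both hypersurfaces, whose interior lies in this complement. Let $G$ be a thin neighbourhood of $c\cup b$ that meets no other hole and no $\partial V_i$ with $i\ne l$. We distinguish two cases.

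\smallskip\noindent
\emph{Case 1: $R\subset V_l$.} Obtain $V_l'$ by removing from $V_l$ a regular neighbourhood of $c\cup b$ inside $G$. Restrict $g_l$ to a neighbourhood of $V_l'$.

\smallskip\noindent
\emph{Case 2: $R\cap V_l=\emptyset$.} The map $g_l$ is a contact map near $y$. It sends the points of $c\setminus\{y\}$ close to $y$ into one component of $N_l\setminus g_l(V_l)$. Since $b$ is Euclidean, we can define $g_l$ near $b$ to be a contact embedding into this component. Removing the ball $g_l(b)$ leaves the component connected. By Lemma~\ref{l:arc}, applied to $P=V_l\cup b$, the map $g_l$ extends to an embedding of a neighbourhood of $V_l\cup c\cup b$ that is a contact map near $c\cup b$. Obtain $V_l'$ by adding to $V_l$ a regular neighbourhood of $c\cup b$ that lies in $G$ and on which this extension is a contact map.

\smallskip
In both cases $V_l'$ is the image of $V_l$ under an isotopy supported in $G$, during which the domain stays inside the larger of $V_l$ and $V_l'$. So the isotopy class of the embedding $V_l\to N_l$ does not change. The isotopy preserves the other domains and fixes the other holes. We thus obtain an admissible position, and $b$ now lies in the image of $R'$.
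\end{proof}

Since $V_i\ne M$, some chamber lies outside $V_i$. Using Lemma~\ref{l:move} finitely many times, we bring each hole of colour $i$ to such a chamber. This proves Theorem~\ref{t:atlas}. \qed

\begin{proof}[Proof of the Corollary]
Let $U_1,\dots,U_k$ be a cover of $M$ by open sets diffeomorphic to $\RR^{2n+1}$, with $k=\B(M)$. Choose balls $V_i\subset U_i$ whose interiors cover $M$, and orientation preserving diffeomorphisms $f_i\colon U_i\to\RR^{2n+1}_\st$. Since $U_i$ is contractible and $SO(2n+1)/U(n)$ is connected, $f_i^*\xi_\st$ is homotopic to $\xi|_{U_i}$. By Theorem~\ref{t:atlas}, the sets $\Int V_i$ are Darboux charts for a contact structure isotopic to $\xi$. Hence $\widetilde\C(M,\xi)\le\B(M)$, and the reverse inequality is obvious.
\end{proof}

The proof of Theorem~\ref{t:atlas} uses a co-orientation of $\xi$ only on each $U_i$ separately. In Case~2 it extends over $c\cup b$, and $b$ is Euclidean for either co-orientation. So the Corollary also holds for contact structures that are not co-orientable, which are allowed in \cite{CKS}.

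\section{A few further results}\label{s:further}

\noindent\textbf{1. Several contact structures at once.}

\begin{proposition}\label{p:several}
Let $\xi_0,\dots,\xi_k$ be contact structures on a closed connected manifold $M$ of dimension at least five. They are isotopic to contact structures that all agree outside one ball if and only if they are all homotopic on the complement of a point.
\end{proposition}

\begin{proof}
Let $V$ be the complement of the interior of a ball around the point. Apply Theorem~\ref{t:atlas} to $\xi=\xi_0$, with $V_i=V$ and with $f_i$ the inclusion into $(M,\xi_i)$. The embeddings $f_i'$ extend to diffeomorphisms of $M$ isotopic to the identity. The pull-backs of the $\xi_i$ under these diffeomorphisms agree with $\xi'$ on $V$. The converse holds because the complement of a point deformation retracts onto $V$.
\end{proof}

\noindent\textbf{2. Hypersurfaces.}
The germ of a contact structure along a hypersurface carries only homotopical information, once $C^0$-small isotopies are allowed.

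\begin{proposition}
Let $\Sigma$ be a closed hypersurface in a manifold of dimension at least five, and let $\xi_0$, $\xi_1$ be contact structures that are homotopic near $\Sigma$. Then there are hypersurfaces $\Sigma_0$ and $\Sigma_1$, obtained from $\Sigma$ by arbitrarily $C^0$-small isotopies, such that the germ of $\xi_0$ along $\Sigma_0$ is isomorphic to the germ of $\xi_1$ along $\Sigma_1$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{p:fine} on a neighbourhood of $\Sigma$. Push $\Sigma$ off the finitely many balls that it meets, by an isotopy supported in slightly larger balls. Call the result $\Sigma_1$, and put $\Sigma_0=\Psi^{-1}(\Sigma_1)$.
\end{proof}

If $\Sigma$ is co-oriented, one can then make both hypersurfaces convex at once, by applying the $C^0$-approximation theorem of Honda and Huang \cite{HH,EP} inside the common germ.

\medskip\noindent\textbf{3. Embeddings of the cork.}
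Any two contact embeddings of a round ball in $\RR^{2n+1}_\st$ into a connected contact manifold are contact isotopic \cite[Theorem 2.6.7]{Ge}. For the ball $D$ of Theorem~\ref{t:cork} this is far from true. For every $n\ge2$, the sphere $S^{2n+1}$ carries infinitely many pairwise non-contactomorphic contact structures homotopic to the standard one \cite{Us,La1}. Embeddings of $D$ that differ by a contactomorphism give contactomorphic twists. Hence there are infinitely many contact embeddings $D\to S^{2n+1}_\st$ no two of which differ by a contactomorphism.

\medskip\noindent\textbf{4. The dimension bound in Theorem~\ref{t:cantor}.}

\begin{proposition}
Let $\xi$ be an overtwisted contact structure on $S^{2n+1}$, and let $Z$ be a compact set such that $(S^{2n+1}\setminus Z,\xi)$ has a contact embedding into $S^{2n+1}_\st$. Then $Z$ has Hausdorff dimension at least $n$.
\end{proposition}

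\begin{proof}
An overtwisted contact manifold contains a plastikstufe $P$, which is a compact $(n+1)$-dimensional submanifold with boundary \cite{BEM}. The sphere $S^{2n+1}_\st$ contains none \cite{Ni}.

Choose a family of contactomorphisms $\varphi_u$ of $\xi$, with $u$ in an open subset of some $\RR^j$, such that $(u,x)\mapsto\varphi_u(x)$ is a submersion on the product of this open set with $P$. The fibres of the submersion have dimension $j-n$. So the preimage of $Z$ has Hausdorff dimension at most $\dim Z+j-n$. If $\dim Z<n$, its projection to $\RR^j$ has measure zero. Then $\varphi_u(P)$ misses $Z$ for almost every $u$, which is impossible.
\end{proof}

\noindent\textbf{5. Dimension three.}
Theorems~\ref{t:cork} and~\ref{t:atlas} are false for $n=1$. Two tight contact structures on a closed $3$-manifold that agree outside a ball are isotopic \cite{El}, whereas $T^3$ carries infinitely many homotopic, pairwise non-isomorphic tight structures \cite{Ka}. Moreover, $\widetilde\C=3$ for overtwisted $3$-spheres \cite{CKS}. The step of our argument that breaks down is Lemma~\ref{l:balls}, where two Legendrian spheres are unlinked.

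\medskip
The two charts that we construct on an overtwisted sphere cannot both be copies of $\RR^{2n+1}_\st$, by \cite[Section 8]{CKS}. Our methods therefore leave untouched the strict form of Lutz's problem, as stated in \cite{CKS}.

\medskip\noindent
\textbf{Question.} Does $\C(S^{2n+1},\xi)=2$ force $\xi$ to be standard when $n\ge2$?

\end{document}
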